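\documentclass[12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fac}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand{\head}[1]{\par\medskip\noindent\textbf{#1}\par\nopagebreak\smallskip\noindent}
\def\A{\mathbb{A}}\def\Q{\mathbb{Q}}\def\Z{\mathbb{Z}}\def\R{\mathbb{R}}\def\C{\mathbb{C}}
\def\SO{\mathrm{SO}}\def\OO{\mathrm{O}}\def\UU{\mathrm{U}}\def\SU{\mathrm{SU}}\def\GU{\mathrm{GU}}
\def\GL{\mathrm{GL}}\def\SL{\mathrm{SL}}\def\Sp{\mathrm{Sp}}\def\Spin{\mathrm{Spin}}\def\GSpin{\mathrm{GSpin}}
\def\Sh{\mathrm{Sh}}\def\NL{\mathrm{NL}}\def\Gal{\mathrm{Gal}}\def\Sym{\mathrm{Sym}}\def\Ad{\mathrm{Ad}}
\def\tr{\operatorname{tr}}\def\cH{\mathcal{H}}\def\bs{\backslash}

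\title[The Tate conjecture for modular fourfolds]{Picard modular surfaces and the Tate conjecture for orthogonal modular fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be the modular fourfold of an even lattice of signature $(4,2)$ which splits two hyperbolic planes. We prove the $\ell$-adic Tate conjecture for $X$ over every abelian number field, in every codimension and for all but finitely many $\ell$.

The proof uses two theta correspondences. Tate classes with generic Arthur parameter are detected by lifting from $\SO(4,2)$ to $\Sp_4$, and are Noether--Lefschetz classes. The remaining primitive classes in the middle degree are detected by lifting from $\UU(2,2)$ to $\UU(1,1)$, and come from Picard modular surfaces.

The second family cannot be omitted. From weight four newforms with vanishing central $L$-values, we obtain algebraic cohomology classes on moduli spaces of lattice polarized K3 surfaces which lie outside the Noether--Lefschetz ring.
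\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\head{Motivation and aim}
The Tate conjecture predicts that Galois invariant classes in $\ell$-adic cohomology come from algebraic cycles. On a Shimura variety these classes can often be counted by automorphic methods, and the difficulty is to find the cycles. For orthogonal Shimura varieties, the standard supply is given by the special cycles of Kudla and Millson. They are known to suffice in small codimension.

We study the middle codimension of orthogonal modular \emph{fourfolds}. Here a central $L$-value can cancel the pole which would detect a special cycle, while the corresponding Tate class survives. We show that such classes are nevertheless algebraic.

\head{Two families of surfaces}
Let $U$ be the even unimodular hyperbolic plane and let $L_0$ be any positive definite even lattice of rank two. Put
\[
L=U\oplus U\oplus L_0,\qquad V=L\otimes\Q,\qquad E=\Q(\sqrt{-\det L_0}).
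\]
Let $D$ be one component of the space of oriented negative planes in $V_\R$. Let $\Gamma_L$ be the group of isometries of $L$ which preserve $D$ and act trivially on $L^\vee/L$. The quotient
\[
X_L=\Gamma_L\bs D
\]
is a quasi-projective fourfold with quotient singularities, and has a canonical model over $\Q$. It is a moduli space of K3 surfaces quasi-polarized by a lattice of rank $16$. When $L_0$ is the ring of integers of $E$, it is the symmetric Hermitian modular fourfold of $E$.

A positive line or plane in $V$ defines a \emph{Noether--Lefschetz} divisor or surface in $X_L$. Let $\lambda$ be the class of the Hodge bundle. We write $\NL^2\subset H^4(X_L)$ for the span of the Noether--Lefschetz surfaces, the products of $\lambda$ with Noether--Lefschetz divisors, and $\lambda^2$. This is the degree four part of the ring generated by $\lambda$ and the Noether--Lefschetz cycles.

A second family comes from the isomorphism $\Spin(V)\simeq\SU(W)$, where $(W,h)$ is the split hermitian space of dimension four over $E$. If $x\in W$ and $h(x,x)\ne0$, then the symmetric space of $\SU(x^\perp)$ is a two-dimensional ball in $D$. We call its image a \emph{Picard modular surface}, positive or negative according to the sign of $h(x,x)$.

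\head{Earlier results}
Harder, Langlands and Rapoport \cite{HLR86} proved the Tate conjecture for Hilbert modular surfaces over abelian fields. The restriction on the field was removed in \cite{Kli87,MR87} by means of the Lefschetz $(1,1)$-theorem. Picard modular surfaces were treated by Blasius and Rogawski \cite{BR92}, and Siegel threefolds by Weissauer \cite{Wei88}. For codimension two on Hilbert modular fourfolds, see \cite{Ram04}.

For $\SO(n,2)$, Bergeron, Millson and M{\oe}glin \cite{BMM17} proved that special cycles span the Hodge classes of codimension $r<(n+1)/3$ in the compact case. Together with Li, they extended this to the non-compact case \cite{BLMM17}. For $n=4$ this covers only divisors. The link between special cycles of middle codimension and poles of standard $L$-functions goes back to Kudla \cite{Kud97}.

On the unitary side, it is known from \cite{GRS97,BMM16} that special cycles see only theta lifts from \emph{split} skew-hermitian spaces. The isogeny between $\UU(2,2)$ and $\SO(4,2)$ was used by Ichino and Prasanna \cite{IP23} to construct Hodge classes. Greer and Tayou \cite[\S6]{GT26} recently asked how the two families of surfaces above are related.

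\head{Main theorems}
We use the formulation of the Tate conjecture for open varieties in \cite[\S7]{Jan90}.

\begin{thm}\label{main}
For all but finitely many primes $\ell$, depending on $L$, the following holds. For every abelian number field $F$ and every $r\ge 0$, the space
\[
H^{2r}\big(X_{L,\overline\Q},\Q_\ell(r)\big)^{\Gal(\overline\Q/F)}
\]
is spanned by classes of algebraic cycles defined over $F$. For $r=2$, it lies in the span of $\NL^2$ and the Picard modular surfaces.
\end{thm}

The Picard modular surfaces are needed. Let $A_2(p)$ be the root lattice $A_2$ with its form multiplied by $p$. Let $n_p$ be the number of newforms in $S_4(\Gamma_0(p))$ with root number $-1$. By the trace formula for the Fricke involution, $n_p\sim p/8$.

\begin{thm}\label{second}
Let $p\equiv2\pmod 3$ be an odd prime and let $L=U\oplus U\oplus A_2(p)$. Then $H^4(X_L,\C)$ contains a subspace of dimension at least $n_p$ which lies in the span of the algebraic classes and meets $\NL^2$ trivially. It is fixed by the Galois group of an abelian number field.
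\end{thm}

The table shows which cycles account for a primitive Tate class of degree four over an abelian field, in terms of its $A$-parameter $\psi$.

\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{c|c|c|c}
\hline
$\psi$ & \textbf{Dual pair} & \textbf{Pole} & \textbf{Cycles}\\
\hline
generic & $(\OO(V),\Sp_4)$ & $s=1$ & Noether--Lefschetz\\
non-generic & $(\UU(W),\UU(1,1))$ & $s=3/2$ & Picard modular\\
\hline
\end{tabular}
\end{center}

\begin{rem}
The restrictions on $F$ and $\ell$ enter only for generic $\psi$. For non-generic $\psi$ we prove that every pure class of type $(2,2)$ is algebraic (Theorem~\ref{nongeneric}). A generic parameter with a summand induced from a ring class character of $E$ can give Tate classes over a dihedral field. We do not prove that those are algebraic.

We use the endoscopic classification of \cite{Art13,Mok15} as stated there, so our results inherit its dependence on the twisted weighted fundamental lemma.
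\end{rem}

\head{Strategy of proof: first occurrence in two theta towers}
\textbf{Step 1: Reduction to discrete series.} The reflections of $U\oplus U$ force every primitive harmonic form of type $(2,2)$ on $X_L$ to come from two discrete series $\delta^\pm$. For these, a theta lift is nonzero as soon as its Kudla--Millson component is, and conversely.

\smallskip\noindent
\textbf{Step 2: Generic parameters.} Each character occurring in $\psi$ gives a pole at $s=1$, hence a lift to $\Sp_4$ and a nonzero period over a Noether--Lefschetz surface. The Galois action on cohomology shows that there are no further Tate classes over abelian fields.

\smallskip\noindent
\textbf{Step 3: Non-generic parameters.} On $\UU(W)$ the relevant pole is at $s=3/2$, where no central value can cancel it. We obtain a lift to some skew-hermitian plane. The summand $U\oplus U$ forces this plane to be split at every prime. The Fourier coefficients of the lift are then periods over Picard modular surfaces.

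\medskip
Section~\ref{sec2} collects the results we quote, and Section~\ref{sec3} contains two local statements. Sections~\ref{sec4} and~\ref{sec5} treat the two global lifts. Section~\ref{sec6} bounds the generic Tate classes, and Section~\ref{sec7} proves the main theorems. Two local integrals are estimated in the appendix.

\section{Notation and preliminaries}\label{sec2}

\subsection{Basic notation}
\begin{itemize}
\item $\A$, $\A_f$: the adeles and finite adeles of $\Q$.
\item $\eta$: the quadratic character of $E/\Q$. The trivial character also counts as quadratic.
\item $\chi_E$: the base change to $E$ of a Dirichlet character $\chi$.
\item $\Gal_F$: the absolute Galois group of $F$. Frobenius elements are geometric.
\item $c_v(\cdot)$: the Satake parameter at $v$, in the standard representation.
\item $L^S$: a partial $L$-function, for a large finite set $S$ of places.
\item $[b]$: the $b$-dimensional irreducible representation of $\SL_2(\C)$.
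\end{itemize}
For each $\ell$ we fix an isomorphism $\C\simeq\overline\Q_\ell$, and use it to identify Betti and \'etale cohomology. A class is \emph{algebraic} if it is a linear combination of cycle classes. A \emph{Tate class} is a class in $H^{2r}(r)$ fixed by some $\Gal_F$. It is \emph{abelian} if $F$ can be taken abelian over $\Q$.

\subsection{Orthogonal and unitary groups}\label{groups}
The group $G=\SO(V)$ is quasi-split. Write $\Sh_K$ for its Shimura variety of level $K$. A quadratic character $\chi$, composed with the spinor norm, gives a locally constant function on $\Sh_K$ for small $K$. The group $\Gal_\Q$ acts on this function through $\chi$.

Let $K_L\subset G(\A_f)$ be the group which preserves $L\otimes\widehat\Z$ and acts trivially on $L^\vee/L$. Its spinor norms are exactly the unit square classes. Hence
\[
\Sh_{K_L}(\C)=\Gamma^+\bs D,\qquad \Gamma^+=\Gamma_L\cap G(\Q).
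\]
Moreover, if $K_1\subset\Spin(V)(\A_f)$ is the preimage of $K_L$, then $\Gamma_1=K_1\cap\Spin(V)(\Q)$ maps onto $\Gamma^+$. The variety $X_L$ is the quotient of $\Sh_{K_L}$ by an involution $\epsilon$ defined over $\Q$. It is induced by the reflection in any vector of $U\oplus U$ of square $2$.

We identify $\Spin(V)$ with $\SU(W)$, and $\GSpin(V)$ with the subgroup of $\GU(W)$ on which the determinant is the square of the similitude factor. The two factors of $\Spin(U\oplus U)=\SL_2\times\SL_2$ are attached to the relative roots of multiplicity one. In $\SU(W)$, such a factor is $\SU(W_1)$ for a hyperbolic plane $W_1\subset W$. Therefore
\begin{equation}\label{sl2}
K_1\supset\SL_2(\Z_p),\quad\text{where }\SL_2\simeq\SU(W_1),\quad\text{for every prime }p.
\end{equation}

\subsection{Harmonic forms}
Let $H^i_K$ be the pure part $W_iH^i(\Sh_K,\C)$. By the theory of weights, it contains all Tate classes of degree $i$. Square-integrable harmonic forms are computed by the discrete spectrum \cite{BC83}, and represent the intersection cohomology $I\!H^*_K$ of the Baily--Borel compactification. They map onto $H^i_K$ compatibly with Hodge types \cite[\S5]{HZ01}. The boundary has codimension three, so this map is bijective for $i=2$.

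\begin{fac}[\cite{BLMM17}]\label{divisors}
The classes of type $(1,1)$ in $H^2_K$ are spanned, on each connected component, by $\lambda$ and the Noether--Lefschetz divisors.
\end{fac}

As a representation of $\OO(4)\times\SO(2)$, the fibre of the bundle of $(r,r)$-forms is $\wedge^r\C^4\otimes\wedge^r\C^4$. Let $\mathsf S$ denote the traceless symmetric square of $\C^4$. Subtracting the case $r=1$ from the case $r=2$, we find that the primitive $(2,2)$-forms have fibre
\begin{equation}\label{primitive}
\det\ \oplus\ (\mathsf S\otimes\det)\ \oplus\ \kappa .
\end{equation}
Here $\kappa$ restricts to $\SO(4)\times\SO(2)$ as $\kappa^+\oplus\kappa^-$, with highest weights $(2,\pm2;0)$. The Laplacian is given by the Casimir operator, so it commutes with equivariant maps between these bundles.

Write $\cH^\pm_K$ for the square-integrable harmonic forms of type $\kappa^\pm$, and put $\cH_K=\cH_K^+\oplus\cH_K^-$. By \cite{VZ84}, these forms generate the discrete series $\delta^\pm$ of $G(\R)^0$ with lowest type $\kappa^\pm$. The types of $\delta^\pm$ have highest weights $(a,\pm b;k)$ with
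\begin{equation}\label{types}
a,b\ge2,\qquad a+b\ge4+|k|,\qquad a+b\equiv k \pmod 2 .
\end{equation}
The sum $\delta=\delta^+\oplus\delta^-$ is an irreducible representation of $G(\R)$, so $\dim\cH^+_K=\dim\cH^-_K$.

We also regard $\delta^\pm$ as representations of $\UU(2,2)$ with trivial central character. Then $\delta^+$ has Harish-Chandra parameter $(\frac32,-\frac32;\frac12,-\frac12)$ and lowest type $(2,-2;0,0)$. All its types $(a_1,a_2;b_1,b_2)$ satisfy $a_1\ge2$ and $a_2\le-2$. Replacing $h$ by $-h$ interchanges $\delta^+$ and $\delta^-$. Both are self-dual.

The forms in $\cH_K$ are cuspidal \cite{Wal84}. By \cite{Bor81} they inject into $H^4_K$ and can be paired with arbitrary classes by
\[
\langle\xi,c\rangle=\int\xi\wedge\bar c .
\]
If $c$ is the class of a surface, this is the period of $\xi$ over it. If $c$ is square-integrable and harmonic, it is the Petersson product. For a cuspidal representation $\pi$, we write $\cH^\pm(\pi)$ for the corresponding harmonic forms of all levels.

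\subsection{Global $A$-parameters}
By \cite{Art13}, a discrete automorphic representation $\pi$ of $G(\A)$ has a parameter $\psi=\boxplus_i\tau_i[b_i]$ of dimension six and determinant $\eta$. The summands are distinct. The $\tau_i$ are self-dual and cuspidal, orthogonal for odd $b_i$ and symplectic for even $b_i$. We call $\psi$ \emph{generic} if all $b_i$ equal $1$.

Only parameters with infinitesimal character $(2,1,0,0,-1,-2)$ contribute to cohomology. We call these six numbers the \emph{weights}. The suffix $[\psi]$ denotes the $\psi$-eigenspace for the unramified Hecke operators invariant under $\OO(V)$. These eigenspaces are mutually orthogonal and are stable under $\Gal_\Q$ and $\epsilon$. The Hodge--Tate comparison theorem \cite{Fal88} is Hecke equivariant. Hence, on both $\Sh_K$ and $X_L$,
\begin{equation}\label{HT}
\dim\{\text{Tate classes in }H^{2r}[\psi]\}\le\dim H^{r,r}[\psi],
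\end{equation}
where $H^{2r}$ is the pure part.

If $\psi$ is generic, then $\pi_\infty$ is a discrete series. In that case $I\!H^*_K[\psi]=H^4_K[\psi]$, and its part of type $(2,2)$ is $\cH_K[\psi]$.

Similarly, a cuspidal representation $\Sigma$ of $\UU(W)(\A)$ has a parameter $\Pi=\boxplus_i\Pi_i[b_i]$ of dimension four over $E$, with conjugate self-dual $\Pi_i$ \cite{Mok15}. If $\Sigma_\infty=\delta^\pm$, then the $\Pi_i$ are tempered everywhere \cite{Car12}.

\begin{lem}\label{shape}
If $\Sigma_\infty=\delta^\pm$ and $\Pi$ is not generic, then $\Pi=\Pi'\boxplus\mu[2]$. Here $\Pi'$ is generic, and $\mu$ is a Hecke character trivial on $\C^\times$ and on $\A^\times$.
\end{lem}
\begin{proof}
The packet at infinity is an Adams--Johnson packet \cite{AMR18}. Its blocks divide $(\frac32,\frac12,-\frac12,-\frac32)$ into consecutive strings. A member is a discrete series only when the Levi factor of each string is compact. The signs attached to the four entries for $\delta^\pm$ are $\pm(+,-,-,+)$. Thus the only possible string of length greater than one is $(\frac12,-\frac12)$.

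This gives the shape of $\Pi$, with $\mu_\infty=1$. The restriction of $\mu$ to $\A^\times$ is $1$ or $\eta$, and $\eta_\infty\neq1$.
\end{proof}

\begin{lem}\label{compare}
Let $\pi$ be cuspidal with $\pi_\infty=\delta$ and parameter $\psi$.
\begin{enumerate}
\item If $\pi$ and $\Sigma$ have a common constituent on $\SU(W)(\A)$, then $c_p(\psi)$ is a scalar multiple of $\wedge^2c_w(\Pi)$ for almost all split primes $p=w\bar w$.
\item There are $\Sigma$ with $\Sigma_\infty=\delta^\pm$ and a Hecke character $\nu$ of $E$ of finite order such that $c_p(\psi)=\nu(w)\wedge^2c_w(\Pi)$ for almost all split $p$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (i) expresses the identification $\mathrm{PGL}_4(\C)=\SO_6(\C)/\{\pm1\}$.

For (ii), pull back a form in $\pi$ to $\GSpin(V)(\A)$. The quotient of $\GU(W)$ by $\GSpin(V)$ is the norm one torus of $E$, whose rational points are discrete in its finite adelic points. For a small compact open subgroup $K'$, we can therefore extend the form invariantly to $\GU(W)(\Q)\GSpin(V)(\A)\C^\times K'$, and by zero elsewhere. The result is a cusp form. Take an irreducible constituent $\widetilde\Sigma$ of the representation it generates. Its central character $\omega$ has finite order, and $\pi_p$ occurs in its restriction to $\GSpin(V)(\Q_p)$.

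At a split prime, $\GU(W)=\GL_4\times\GL_1$, and $\widetilde\Sigma_p$ acts on $\GL_1$ through $\omega_{\bar w}$. The six cocharacters defining the standard representation are $t\mapsto(t_{ij},t)$, where $t_{ij}$ is diagonal with $t$ in positions $i,j$ and $1$ elsewhere. This proves (ii), with $\nu$ the conjugate of $\omega$ and $\Sigma$ a constituent of the restriction of $\widetilde\Sigma$.
\end{proof}

\subsection{Galois representations}
A cuspidal representation of $\GL_n$ over $\Q$ or $E$ with regular integral infinitesimal character has a semisimple $\ell$-adic representation matching its Satake parameters \cite{HLTT16}. In the polarized case, the Hodge--Tate weights are given by the infinitesimal character \cite{CH13}.

\begin{fac}[\cite{Hui23}]\label{hui}
In the polarized case with $n\le6$, this representation is irreducible for all but finitely many $\ell$.
\end{fac}

An odd-dimensional summand of $\psi$ contains the weight $0$, so there are zero or two of them. Grouping them together, write $\psi=\psi_1\boxplus\dots\boxplus\psi_k$ with each $\psi_j$ of minimal even dimension. We need the following consequence of Kottwitz's formula. For our groups that formula is proved by Zhu \cite[Chapter 9]{Zhu24}, using \cite{Pen19}.

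\begin{fac}\label{kottwitz}
Let $K$ be neat. There are rational numbers $a_j$ such that, for almost all $p$,
\[
\sum_i(-1)^i\tr\big(\mathrm{Frob}_p\mid I\!H^i_K[\psi](2)\big)=\sum_j a_j\tr c_p(\psi_j).
\]
\end{fac}

\subsection{Theta lifts and special periods}
All unitary spaces below have even dimension, and we take trivial splitting characters.

\begin{fac}[{\cite{GJS09}, \cite[\S\S9--10]{Yam14}}]\label{poles}
Let $\pi$ and $\Sigma$ be cuspidal representations of $G(\A)$ and $\UU(W)(\A)$.
\begin{enumerate}
\item If $L^S(s,\pi)$ has a pole at $s=1$, then the theta lift of $\pi$ to $\Sp_4$ is nonzero.
\item If the first nonzero theta lift of $\pi$ is to $\Sp_4$, then the complete standard $L$-function of $\pi$ has a pole at $s=1$.
\item If $L^S(s,\Sigma)$ has a pole at $s=3/2$, then $\Sigma$ has a nonzero theta lift to $\UU(Y)$ for some skew-hermitian plane $Y$.
\end{enumerate}
\end{fac}

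Parts (i) and (ii) are stated in the references for $\OO(V)$, up to twists by sign characters. To pass to $G$, induce $\pi$ to $\OO(V)(\A)$ and sum over $G(\Q)\bs\OO(V)(\Q)$. The resulting space of cusp forms is stable under sign twists. By unfolding, its theta lift vanishes exactly when that of $\pi$ does.

Let $Z(T,\varphi)$ be Kudla's weighted special cycle \cite{Kud97}, for a positive definite binary matrix $T$ and $\varphi\in\mathcal S(V(\A_f)^2)$. These cycles span the same space as the Hecke translates of the Shimura subvarieties of the groups $\SO(x^\perp)$, for positive planes $x\subset V$. These subvarieties are defined over $\Q$. The analogous cycles $Z(t,\varphi)$ for $\UU(W)$, with $t>0$, are combinations of positive Picard modular surfaces.

\begin{fac}[\cite{KM90}]\label{KM}
Let $\xi$ be a cuspidal harmonic $4$-form, and let $\varphi_{KM}$ be the Kudla--Millson Schwartz form. The lift $\int\theta(\varphi_{KM}\otimes\varphi)\wedge\xi$ is holomorphic. It is a Siegel form of genus $2$ and weight $3$ in the orthogonal case, and an elliptic form of weight $4$ in the unitary case. Its positive definite Fourier coefficients are the periods of $\xi$ over $Z(T,\varphi)$, respectively $Z(t,\varphi)$.
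\end{fac}

\section{Two properties of the local theta liftings}\label{sec3}

\subsection{A test vector at the real place}
We recall Howe's theory \cite[\S\S3--4]{How89}. Let $\varpi$ be an irreducible quotient of the Fock model under one member of a dual pair. Every type of minimal degree in $\varpi$ occurs in the joint harmonics. The joint harmonics of such a type generate the maximal $\varpi$-isotypic quotient under the dual pair.

We need two explicit cases; see \cite{Ada07}.
\begin{itemize}
\item For $(\UU(2,2),\UU(1,1))$, the degree of a type is the sum of the absolute values of the entries of its highest weight.
\item For $(\OO(4,2),\Sp_4(\R))$, consider a type whose $\OO(4)$-factor has highest weight $(a,b)$ with $b>0$. Its degree is $a+b+e$. Here $e$ is $0$, $2$ or $k$, according as the $\OO(2)$-factor is trivial, the determinant, or of weight $\pm k\ne0$. It occurs in the joint harmonics only if $e=0$.
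\end{itemize}

The next lemma is the case at hand of a principle used in \cite{BMM16,BMM17}.

\begin{lem}\label{test}
\begin{enumerate}
\item Let $\pi$ be cuspidal with $\pi_\infty=\delta$. If all periods of $\cH^+(\pi)$ over the cycles $Z(T,\varphi)$ vanish, then the theta lift of $\pi$ to $\Sp_4$ is zero.
\item Let $\Sigma$ be cuspidal with $\Sigma_\infty=\delta^+$. If all periods of $\cH^+(\Sigma)$ over the cycles $Z(t,\varphi)$ vanish, then the theta lift of $\Sigma$ to the quasi-split group $\UU(1,1)$ is zero.
\end{enumerate}
\end{lem}
\begin{proof}
There are no singular modular forms in the weights of Fact~\ref{KM}. So the hypothesis says that all Kudla--Millson lifts vanish. Since the theta integral is equivariant, it suffices to show that $\varphi_{KM}(\kappa^+)$ generates the maximal $\delta^+$-isotypic quotient of the Fock model. In case (i), the vanishing on $\delta^-$ then follows by translating by $G(\R)$.

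We use the Fock model expression for $\varphi_{KM}$ from \cite{KM90}. In the unitary case, it sends a highest weight vector of $\kappa^+$ to a nonzero multiple of $z_1^2w_2^2$, where $z,w$ are the dual variables attached to the positive plane. This polynomial is jointly harmonic. The type $\kappa^+$ has degree $4$, which is minimal in $\delta^+$. Howe's theorem gives (ii).

In the orthogonal case, $\varphi_{KM}$ sends $(u_1\wedge u_2)\otimes(u_1'\wedge u_2')$ to a fixed nonzero multiple of
\[
\det\big((u_i,z_j)\big)\,\det\big((u_i',z_j)\big),\qquad z_1,z_2\in\C^4 .
\]
Take $u_i=u_i'$ spanning an isotropic plane. We see that $\varphi_{KM}$ maps $\kappa$ onto the joint harmonics of type $\kappa\boxtimes1$ for $\OO(4)\times\OO(2)$.

The representation of $\OO(4,2)$ induced from $\delta^+$ is $\delta_1\oplus\delta_2$, with lowest types $\kappa\boxtimes1$ and $\kappa\boxtimes\det$. By \eqref{types}, all other types have degree at least $6$. Hence $\kappa\boxtimes\det$, of degree $6$, has minimal degree in $\delta_2$. It does not occur in the joint harmonics, so $\delta_2$ is not a quotient of the Fock model. The type $\kappa\boxtimes1$ has minimal degree in $\delta_1$. Howe's theorem for $\delta_1$ and Frobenius reciprocity now give (i).
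\end{proof}

\subsection{Vanishing at the finite places}

\begin{lem}\label{aniso}
Let $p$ be non-split in $E$, and let $Y_p$ be the anisotropic skew-hermitian plane over $E_p$. The Weil representation of $\UU(W_p)\times\UU(Y_p)$ has no nonzero vector fixed by the group $\SL_2(\Z_p)$ of \eqref{sl2}.
\end{lem}
\begin{proof}
Its restriction to $\SU(W_1)=\SL_2$ is a multiple of the Weil representation of an anisotropic quadratic space of dimension four. Every such space is isometric to the quaternion division algebra $B$ with its reduced norm. We may thus take the additive character to have conductor $\Z_p$.

A function on $B$ fixed by $\SL_2(\Z_p)$ is supported on the maximal order $\mathcal O_B$, and so is its Fourier transform. The function is therefore invariant under translation by $\mathcal O_B^\vee$. As $\mathcal O_B^\vee$ is strictly larger than $\mathcal O_B$, the function is zero.
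\end{proof}

\section{The global theta lifts from $\SO(V)$ to $\Sp_4$}\label{sec4}

For a quadratic character $\chi$, let $Z_\chi\subset\varinjlim_KH^4_K$ be the span of the classes $\chi\cdot[Z(T,\varphi)]$. It is stable under $G(\A_f)$ and consists of combinations of Noether--Lefschetz surfaces. The group $\Gal_\Q$ acts on $Z_\chi(2)$ through $\chi$.

Conversely, every Noether--Lefschetz surface lies in $\sum_\chi Z_\chi$. Indeed, by strong approximation for $\Spin(x^\perp)$, the components of the Shimura variety of $\SO(x^\perp)$ are separated by characters of the spinor norm.

For generic $\psi$, let $t(\psi)\in\{0,1,2\}$ be the number of its one-dimensional summands.

\begin{prop}\label{lower}
Let $\psi$ be generic. The abelian Tate classes in $H^4_K[\psi]$ which lie in the span of the Noether--Lefschetz surfaces form a space of dimension at least $t(\psi)\dim\cH^+_K[\psi]$.
\end{prop}
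\begin{proof}
Let $\chi$ be a summand of $\psi$ of dimension one. The forms in $\varinjlim_K\cH^+_K[\psi]$ orthogonal to $Z_\chi$ make up a $G(\A_f)$-module. Suppose that it is nonzero. Then it contains $\cH^+(\pi)$ for some irreducible cuspidal $\pi$. By Lemma~\ref{test}, the lift of $\pi\otimes\chi$ to $\Sp_4$ vanishes.

On the other hand, $L^S(s,\pi\otimes\chi)$ is the product of $\zeta^S(s)$ and unitary cuspidal $L$-functions, none of which vanishes at $s=1$. This contradicts Fact~\ref{poles}(i).

Averaging over $K$, we conclude that $\dim Z_\chi^K[\psi]\ge\dim\cH^+_K[\psi]$. For distinct $\chi$ these spaces are independent, because their Galois characters differ.
\end{proof}

For non-generic parameters the pole may disappear.

\begin{prop}\label{cancel}
Let $\tau$ come from a newform of weight $4$ with trivial character, and suppose that $L(\frac12,\tau)=L(\frac12,\tau\otimes\eta)=0$. Let $\psi$ be a quadratic twist of $\tau[2]\boxplus1\boxplus\eta$. Then $\cH_K[\psi]$ is orthogonal to every Noether--Lefschetz surface.
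\end{prop}
\begin{proof}
Otherwise some cuspidal representation with parameter $\psi$ has a nonzero period over some $Z_\chi$. By Fact~\ref{KM}, a twist $\pi$ of it has a nonzero lift to $\Sp_4$. Write its parameter as $\chi'\otimes(\tau[2]\boxplus1\boxplus\eta)$. An earlier nonzero lift would force $p$ to be an eigenvalue of $c_p(\pi)$ for almost all $p$, which is not the case. So the complete $L$-function of $\pi$ has a pole at $s=1$, by Fact~\ref{poles}(ii).

The Langlands exponents of a member of a local $A$-packet are bounded by those of its parameter; see \cite[\S2.2]{Art13} and \cite[\S3]{BLMM17}. Here they are at most $1/2$. Local factors of tempered representations are holomorphic for $\mathrm{Re}(s)>0$. By multiplicativity \cite{Yam14}, every local factor of $\pi$ is then holomorphic at $s=1$. Hence
\[
L^S(s,\pi)=L^S(s-\tfrac12,\tau\otimes\chi')\,L^S(s+\tfrac12,\tau\otimes\chi')\,L^S(s,\chi')\,L^S(s,\chi'\eta)
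\]
has a pole at $s=1$. The last two factors have a pole there only if $\chi'\in\{1,\eta\}$, and it is simple. In that case the first factor vanishes, a contradiction.
\end{proof}

\section{The global theta lifts from $\UU(W)$ to $\UU(1,1)$}\label{sec5}

In this section the level is $K_L$.

\begin{thm}\label{picard}
Let $\psi$ be non-generic. Every nonzero $\xi\in\cH_{K_L}[\psi]$ has a nonzero period over some Picard modular surface.
\end{thm}
\begin{proof}
Suppose that all these periods vanish, and write $\xi=\xi^++\xi^-$. After replacing $h$ by $-h$ if necessary, we may assume that $\xi^+\ne0$. The volume element of a positive Picard modular surface is fixed by the second factor of $\UU(2)\times\UU(2)$. This factor has no invariants in $\kappa^-$, so $\xi^-$ restricts to zero on such a surface. Thus all periods of $\xi^+$ over positive Picard modular surfaces vanish.

Choose a compact open subgroup $K'\subset\UU(W)(\A_f)$ such that $K'\cap\SU(W)(\A_f)=K_1$ and $\det K'$ contains no nontrivial root of unity of $E$. Then $\Gamma_1\bs D$ is a component of the unitary Shimura variety of level $K'$. Extend $\xi^+$ by zero to the other components. The $\UU(W)(\A_f)$-module it generates contains $\cH^+(\Sigma)$ for an irreducible cuspidal $\Sigma$ with the following properties:
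\begin{itemize}
\item $\Sigma_\infty=\delta^+$, and $\Sigma$ has a nonzero $K_1$-fixed vector;
\item $\cH^+(\Sigma)$ has zero period over every positive Picard modular surface;
\item the parameter $\Pi$ of $\Sigma$ is related to $\psi$ as in Lemma~\ref{compare}(i).
\end{itemize}

If $\Pi$ were generic, all eigenvalues of $c_p(\psi)$ would have the same absolute value for almost all split $p$. This is impossible for non-generic $\psi$. So $\Pi=\Pi'\boxplus\mu[2]$ as in Lemma~\ref{shape}.

We can write $\mu(z)=\mu_1(z/\bar z)$ for an automorphic character $\mu_1$ of $\UU(1)$ which is trivial at infinity. The function $\mu_1\circ\det$ is locally constant on the Shimura variety. Twisting by its inverse preserves the first two properties, so we may assume that $\mu=1$. Then
\[
L^S(s,\Sigma)=\zeta_E^S(s-\tfrac12)\,\zeta_E^S(s+\tfrac12)\,L^S(s,\Pi').
\]
The last two factors converge absolutely at $s=3/2$, so there is a pole at that point. By Fact~\ref{poles}(iii), $\Sigma$ has a nonzero lift to $\UU(Y)$ for some skew-hermitian plane $Y$.

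For each prime $p$, the representation $\Sigma_p^\vee$ is thus a quotient of the local Weil representation. By \eqref{sl2} it has an $\SL_2(\Z_p)$-fixed vector, and this vector lifts to a fixed vector in the Weil representation. Lemma~\ref{aniso} shows that $Y_p$ is split. A skew-hermitian plane is split exactly when its discriminant is a norm. By the product formula and the Hasse principle, $Y$ is therefore split over $\Q$. This contradicts Lemma~\ref{test}(ii).
\end{proof}

\section{The relationship between Tate classes and poles of $L$-functions}\label{sec6}

Let $\psi$ be generic with $\cH_K[\psi]\ne0$. Choose $\Pi$ and $\nu$ as in Lemma~\ref{compare}(ii). By \cite{LRS99}, the eigenvalues of $c_p(\psi)$ are bounded by $p^\theta$ for a fixed $\theta<1/2$. Hence $\Pi=\boxplus_i\Pi_i$ is generic.

Let $\rho_i$ be the representation of $\Gal_E$ whose Frobenius class at $w$ is $(\mathrm Nw)^{3/2}c_w(\Pi_i)$. Put
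\[
\rho=\bigoplus_i\rho_i,\qquad \rho_\psi=(\wedge^2\rho)(3)\otimes\nu .
\]
Then $\rho_\psi$ matches $c_p(\psi)$ at almost all split primes, and has Hodge--Tate weights $2,1,0,0,-1,-2$. For the rest of this section we assume that \emph{every $\rho_i$ is irreducible}. By Fact~\ref{hui}, this excludes finitely many $\ell$.

\begin{lem}\label{characters}
Counted with multiplicity, at most $t(\psi)$ constituents of $\rho_\psi$ have the form $\chi_E$ for a Dirichlet character $\chi$.
\end{lem}
\begin{proof}
Fix $\chi$ and put $\mu=\chi_E\nu^{-1}$. Consider
\begin{equation}\label{wedge}
\prod_iL^S(s,\Pi_i,\wedge^2\otimes\mu^{-1})\prod_{i<j}L^S(s,\Pi_i\times\Pi_j\otimes\mu^{-1}).
\end{equation}
At split primes it has the same Euler factors as
\[
L^S(s,\psi\otimes\chi^{-1})\,L^S(s,\psi\otimes\chi^{-1}\eta).
\]
In both functions, the product over inert primes converges absolutely near $s=1$. So the order of the pole of \eqref{wedge} at $s=1$ is the number of summands of $\psi$ among $\chi$ and $\chi\eta$.

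No factor of \eqref{wedge} vanishes at $s=1$, by Shahidi's non-vanishing theorem \cite{Sha81}. By Schur's lemma, each of the corresponding representations $\wedge^2\rho_i$ and $\rho_i\otimes\rho_j$ contains $\mu(-3)$ at most once. It thus suffices to show that whenever it does, the corresponding factor has a pole.

If $\rho_i\otimes\rho_j$ contains $\mu(-3)$, then $\Pi_j\simeq\Pi_i^\vee\otimes\mu$, and the Rankin--Selberg factor has a pole. If $\dim\rho_i=2$, the assertion for $\wedge^2\rho_i$ concerns a Hecke character and is clear. If $\dim\rho_i=3$, then $\wedge^2\rho_i$ is irreducible and contains no character.

Finally, suppose that $\Pi$ is cuspidal and $\wedge^2\rho$ contains $\mu(-3)$. Then $\rho$ is symplectic with this multiplier. Hence $\Pi\simeq\Pi^\vee\otimes\mu$, and the central character of $\Pi$ is $\mu^2$. If the exterior square factor has no pole, then $L^S(s,\Pi,\Sym^2\otimes\mu^{-1})$ has one. In that case $\Pi$ descends to split $\GSpin_4$ by \cite{HS16}; see also \cite{AR11}. That is,
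\[
\Pi=\pi_1\boxtimes\pi_2,
\]
where the $\pi_i$ are cuspidal on $\GL_2$ and the product of their central characters is $\mu$.

The adjoint lifts $\Ad(\pi_i)$ have regular integral infinitesimal characters, and so have Galois representations $r_i$. Comparing Frobenius traces gives
\[
(\Sym^2\rho)(3)\otimes\mu^{-1}\simeq1\oplus(r_1\otimes r_2).
\]
Thus $\rho\otimes\rho$ contains $\mu(-3)$ twice, contrary to Schur's lemma.
\end{proof}

\begin{thm}\label{generic}
Every abelian Tate class in $H^4_K[\psi]$ lies in the span of the Noether--Lefschetz surfaces.
\end{thm}
\begin{proof}
We may assume that $K$ is neat. Number the $\psi_j$ so that $\psi_1$ contains both weights $0$. For $j>1$, the summand $\psi_j$ is cuspidal, self-dual and regular. It has a Galois representation $\sigma_j$ with no Hodge--Tate weight $0$.

Fact~\ref{kottwitz} and the Chebotarev theorem give
\[
\big[H^4_K[\psi](2)\big]=a_1[\rho_\psi]+\sum_{j>1}(a_j-a_1)[\sigma_j]
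\]
in the rational Grothendieck group of $\Gal_E$. Counting the Hodge--Tate weight $0$ on both sides, we get $a_1=\dim\cH^+_K[\psi]$.

The space of abelian Tate classes is a sum of Dirichlet characters, and no $\sigma_j$ contains a character of finite order. By Lemma~\ref{characters}, this space has dimension at most $t(\psi)\,a_1$. Proposition~\ref{lower} provides a subspace of that dimension inside the span of the Noether--Lefschetz surfaces.
\end{proof}

\section{Application to the Tate conjecture}\label{sec7}

From now on $H^i$ denotes the pure cohomology of $X_L$, that is, the $\epsilon$-invariant part of $H^i_{K_L}$. Write $\cH$ for the $\epsilon$-invariant part of $\cH_{K_L}$.

\subsection{Classes of type $(2,2)$}

\begin{lem}\label{reflection}
We have $H^{2,2}=\lambda H^{1,1}\oplus\cH$.
\end{lem}
\begin{proof}
Identify $U\oplus U$ with $M_2(\Z)$, equipped with the determinant. By the Smith normal form, each of its rational vectors can be moved into the first hyperbolic plane. So every $x\in V$ is orthogonal to a vector of $U\oplus U$ of square $2$. The reflection in that vector induces $\epsilon$. Hence $\epsilon$ preserves every Noether--Lefschetz divisor of $\Sh_{K_L}$. By Fact~\ref{divisors}, it fixes every square-integrable harmonic $(1,1)$-form.

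Now decompose an $\epsilon$-invariant primitive harmonic $(2,2)$-form according to \eqref{primitive}. The first component corresponds to an anti-invariant square-integrable harmonic function. Such a function is constant, hence zero. The second corresponds, through the inclusion of $\mathsf S$ in $\C^4\otimes\C^4$, to an anti-invariant harmonic $(1,1)$-form. It is zero by the preceding paragraph. Only the component in $\cH$ remains.

The sum is direct, because the pairing is definite on $\cH$ and $\cH$ is orthogonal to $\lambda H^{1,1}$.
\end{proof}

\begin{thm}\label{nongeneric}
If $\psi$ is non-generic, then $H^{2,2}[\psi]$ lies in the span of $\NL^2$ and the Picard modular surfaces.
\end{thm}
\begin{proof}
Let $P\subset H^{2,2}$ be the span of $\lambda H^{1,1}$ and the Picard modular surfaces. It is Hecke stable, and $\lambda H^{1,1}\subset\NL^2$ by Fact~\ref{divisors}. If $P[\psi]\ne H^{2,2}[\psi]$, then Lemma~\ref{reflection} provides a nonzero $\xi\in\cH[\psi]$ orthogonal to $P[\psi]$. It is then orthogonal to all of $P$, contradicting Theorem~\ref{picard}.
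\end{proof}

\subsection{Proof of Theorem~\ref{main}}
The cases $r=0$ and $r\ge4$ are trivial. By Fact~\ref{divisors}, $H^{1,1}$ is algebraic. By the hard Lefschetz theorem for square-integrable harmonic forms, so is $H^{3,3}=\lambda^2H^{1,1}$. The cases $r=1,3$ now follow from \eqref{HT}.

Let $r=2$. Only finitely many $\psi$ contribute to $H^4$, and we treat each separately. If $\psi$ is non-generic, we apply Theorem~\ref{nongeneric} and \eqref{HT}. If $\psi$ is generic and $\cH_{K_L}[\psi]=0$, there are no Tate classes by \eqref{HT}. Otherwise we apply Theorem~\ref{generic}, excluding finitely many $\ell$, and average under $\epsilon$.

Hence every class fixed by $\Gal_F$ lies in the span of $\NL^2$ and the Picard modular surfaces. Averaging these cycles over their $\Gal_F$-orbits gives cycles defined over $F$. \qed

\subsection{Proof of Theorem~\ref{second}}
Here $E=\Q(\sqrt{-3})$, and $p$ is inert in $E$. Let $\tau$ come from a newform in $S_4(\Gamma_0(p))$ with root number $-1$. Since $\eta(-p)=1$, the twist $\tau\otimes\eta$ also has root number $-1$. Therefore
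\begin{equation}\label{zeros}
L(\tfrac12,\tau)=L(\tfrac12,\tau\otimes\eta)=0.
\end{equation}

\smallskip\noindent\emph{A hermitian lattice.}
Take $W=E^4$, with $h$ equal to the standard skew-hermitian form divided by $\sqrt{-3}$. The lattice $M_0=\mathcal O_E^4$ is self-dual for the trace of $h$. The isogeny can be chosen so that $\SU(M_0)$ preserves $U\oplus U\oplus A_2$ \cite{KRW21}. The lattice $L$ contains $(U\oplus U\oplus A_2)(p)$ with index $p^2$. So at each prime $q\ne p$, the factor of $K_1$ is the maximal compact subgroup $\SU(M_{0,q})$.

At $p$, the parahoric subgroup attached to $L_p$ has reductive quotient of type $\SO_4^+\times\SO_2^-$. It is maximal and not hyperspecial. In $\SU(W_p)$ it is therefore the stabilizer of a lattice $M_p$ with
\begin{equation}\label{vertex}
pM_p^\vee\subset M_p\subset M_p^\vee,\qquad [M_p^\vee:M_p]=p^4 .
\end{equation}
Let $M$ equal $M_p$ at $p$ and $M_0$ elsewhere. Then $\Gamma_1\subset\SU(M)$.

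The determinants of $\UU(M\otimes\widehat\Z)$ include all $a/\bar a$ with $a\in\widehat{\mathcal O}_E^\times$, and $E$ has class number one. Hence the unitary Shimura variety of this level is connected.

\smallskip\noindent\emph{A harmonic form.}
Write $\GU(1,1)=(\GL_2\times E^\times)/\GL_1$, and let $E^\times$ act trivially. The newform then generates an irreducible cuspidal representation $\sigma$ of $\UU(1,1)(\A)$, with
\[
L(s,\sigma)=L(s,\tau)L(s,\tau\otimes\eta).
\]
By \eqref{zeros} and the Rallis inner product formula \cite{Yam14}, its lift to $\UU(W_1)$ vanishes. Its lift $\Sigma$ to $\UU(W)$ is therefore cuspidal, and it is nonzero because we are in the stable range \cite{Ral84}. It is irreducible by Howe duality. Its parameter is $\tau_E\boxplus1[2]$, where $\tau_E$ is the base change of $\tau$. By \cite{Li90}, $\Sigma_\infty$ is one of $\delta^\pm$.

By the inner product formula of \cite{GQT14}, the norm of the lift of factorizable data is a nonzero constant times
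\[
L^S(\tfrac32,\sigma)\prod_{v\in S}\mathcal Z_v,\qquad
\mathcal Z_v=\int_{\UU(1,1)(\Q_v)}\langle\omega(g)\varphi_v,\varphi_v\rangle\,\overline{\langle\sigma(g)f_v,f_v\rangle}\,dg .
\]
At the finite places take the new vectors and the characteristic function of $M\otimes\widehat\Z$, so that $S=\{\infty,3,p\}$. The integrals $\mathcal Z_3$ and $\mathcal Z_p$ are nonzero by Lemma~\ref{integrals}. Since $\Sigma\ne0$, we can also make $\mathcal Z_\infty$ nonzero. Thus $\Sigma$ has a vector fixed by $\UU(M\otimes\widehat\Z)$.

We obtain a nonzero form in $\cH^+_{K_L}$ or $\cH^-_{K_L}$. Let $\xi$ be a nonzero component of it, with parameter $\psi$. As $\epsilon$ interchanges $\kappa^+$ and $\kappa^-$, the form $\xi+\epsilon^*\xi$ is a nonzero element of $\cH[\psi]$.

\smallskip\noindent\emph{Its parameter.}
By Lemma~\ref{compare}(i), $c_q(\psi)$ is a scalar multiple of $c_q(\tau[2]\boxplus1\boxplus\eta)$ for almost all split $q$. Comparing absolute values, and using self-duality, we see that the scalar is $\pm1$ and that $\psi=\tau'[2]\boxplus\phi$ with $\dim\phi=2$.

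The parameter $\phi$ is orthogonal of determinant $\eta$, so it is induced from a character of $\A_E^\times/E^\times\A^\times$. This character takes the values $\pm1$ at almost all split primes. It is thus quadratic and invariant under conjugation, and $\phi=\chi\boxplus\chi\eta$ for a quadratic character $\chi$.

The Galois representations of $\tau'$ and $\tau\otimes\chi$ agree on $\Gal_E$. After interchanging $\chi$ and $\chi\eta$ if necessary, we conclude that
\[
\psi=\chi\otimes(\tau[2]\boxplus1\boxplus\eta).
\]

\smallskip\noindent\emph{Conclusion.}
Distinct newforms of level $p$ are not quadratic twists of one another, so they give distinct $\psi$. The sum of the corresponding spaces $\cH[\psi]$ has dimension at least $n_p$. It is algebraic by Theorem~\ref{nongeneric}. It is orthogonal to $\lambda H^{1,1}$, and to the Noether--Lefschetz surfaces by Proposition~\ref{cancel}. Since the pairing is definite on $\cH$, it meets $\NL^2$ trivially.

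Finally, Fact~\ref{kottwitz} and purity show that all $\Gal_E$-constituents of $H^4[\psi](2)$ equal $\chi_E$. The action on algebraic classes has finite image, hence is semisimple. So $\cH[\psi]$ is fixed over the compositum of $E$ and the field of $\chi$. \qed

\appendix
\section{Two local zeta integrals}

\begin{lem}\label{integrals}
For the data chosen in the proof of Theorem~\ref{second}, both $\mathcal Z_p$ and $\mathcal Z_3$ are nonzero.
\end{lem}
\begin{proof}
Normalize $\varphi_v$ and $f_v$ to have norm one.

At $p$, both vectors are fixed by the Iwahori subgroup $I$, to which we give volume one. The double cosets $IwI$ are indexed by the infinite dihedral group, and have volume $p^{l(w)}$. The representation $\sigma_p$ is Steinberg, so its matrix coefficient at $w$ is $(-p)^{-l(w)}$.

The vector $\omega(w)\varphi_p$ is a multiple of the characteristic function of $p^nM_p$ or $p^nM_p^\vee$ for some $n$. By \eqref{vertex}, this lattice contains or is contained in $M_p$ with index $p^{4l(w)}$. Hence $|\langle\omega(w)\varphi_p,\varphi_p\rangle|=p^{-2l(w)}$. There are two elements of each positive length, and therefore
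\[
|\mathcal Z_p|\ge1-2\sum_{n\ge1}p^{-2n}=1-\frac2{p^2-1}>0 .
\]

At $3$, the group $\UU(1,1)(\Q_3)$ acts transitively on the vertices of the tree of $\mathrm{PGL}_2(\Q_3)$. The stabilizer of the standard vertex is generated by $\SL_2(\Z_3)$ and the diagonal units. It fixes both vectors, and we give it volume one.

Let $\varpi=\sqrt{-3}$. For $n\ge1$, the double coset of $\mathrm{diag}(\varpi^n,\bar\varpi^{-n})$ has volume $4\cdot3^{n-1}$. On it, the matrix coefficient of $\varphi_3$ has absolute value $[M_3:\varpi^nM_3]^{-1/2}=3^{-2n}$, and that of $f_3$ has absolute value at most one. Thus
\[
|\mathcal Z_3|\ge1-\sum_{n\ge1}4\cdot3^{-n-1}=\frac13 . \qedhere
\]
\end{proof}

\end{document}
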